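\documentclass[a4paper,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\pl}{\mathfrak{p}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\title{On the linear independence of the special values of a $p$-adic Dirichlet series in an arithmetic progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that the values of a non-zero Kubota--Leopoldt $p$-adic $L$-function at the integers $2\le k\le s$ of any arithmetic progression span a $\Q$-vector space of dimension $\gg\sqrt{s/\log s}$. In particular, every such function is irrational on a set of positive integers which is dense in $\Z_p$. Earlier asymptotic results had to take all branches of the $L$-function together. The result follows from a theorem on Dirichlet series with periodic coefficients which holds at every place of $\Q$. The proof also gives a measure of simultaneous approximation, for the real as well as the $p$-adic values, whose exponent tends to $1$.
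\end{abstract}

\section{Introduction}
Let $f\colon\Z\to\Qb$ be periodic, and let $L(k,f)=\sum_{m\ge1}f(m)m^{-k}$ for integers $k\ge2$. If $f(-m)=(-1)^kf(m)$, this number is an algebraic multiple of $\pi^k$. For the values of the other parity, called non-critical, we have the following results:
\begin{itemize}
\item The numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ span a space of dimension $\gg\log s$ over $\Q$. (K.~Ball and T.~Rivoal \cite{BR}, 2001)
\item The same bound holds for every $f\neq0$, both for odd and for even $k$. (M.~Nishimoto \cite{Nis}, 2011)
\item For the odd zeta values, the dimension is at least $0.21\sqrt{s/\log s}$ when $s$ is large. (S.~Fischler \cite{Fis}, 2021)
\item At least $2.78\sqrt{s\log\log s/\log s}$ of them are irrational when $s$ is large. (S.~Fischler, L.~Lai, J.~Sprang and W.~Zudilin \cite{FLSZ}, 2026)
\item The algebraic independence of the non-critical values of the primitive Dirichlet $L$-functions has been announced, with a Lean formalization. (OpenAI, December 2026; see \cite[Input 4.4]{Xia})
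\end{itemize}
The last statement, which is not used here, settles the qualitative problem over $\C$. It contains no measure of approximation and says nothing about $p$-adic values.

Let $L_p(k,\chi)$ be the Kubota--Leopoldt $L$-function, let $\omega$ be the Teichm\"uller character, and put $\zeta_p(k)=L_p(k,\omega^{1-k})$. Much less is known about these numbers:
\begin{itemize}
\item Some individual values are irrational, beginning with $\zeta_2(3)$ and $\zeta_3(3)$. (F.~Calegari \cite{Cal}, 2005)
\item The numbers $L_p(k,\chi\omega^{1-k})$, $2\le k\le s$, span a space of dimension $\gg\log s$ over any number field. (J.~Sprang \cite{Spr}, 2020)
\item The number of irrationals among $\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)$ is $\gg\sqrt{s/\log s}$. (L.~Lai and J.~Sprang \cite{LS}, 2023)
\end{itemize}
In the last two results the character changes with $k$. For odd $p$ they mix the values of $(p-1)/2$ different analytic functions. To study one function we must fix $k$ modulo $p-1$, but the symmetry used in these constructions fixes $k$ only modulo $2$. As far as I know, for $p\ge5$ it was open whether a given function $L_p(\,\cdot\,,\chi)$ takes infinitely many irrational values at the positive integers.

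In this paper we show how to fix $k$ modulo any integer, and we obtain a bound of the order of Fischler's in each residue class.

Let $v$ be $\infty$ or a prime $p$. Let $\C_v$ be $\C$ or $\C_p$ accordingly, and fix an embedding $\Qb\subset\C_v$.

\begin{definition}\label{def:Z}
A periodic function $f\colon\Z\to\Qb$ is \emph{admissible} if $v=\infty$, or if $v=p$ and $f$ vanishes on $p\Z$. For such $f$ and $k\ge2$ we put
\[
Z(k,f)=\frac12\sum_{m\ne0}\frac{\sgn(m)f(m)}{m^k}\quad(v=\infty),\qquad
Z(k,f)=\frac1{k-1}\lim_{T}\frac1T\sum_{m=1}^T\frac{f(m)}{m^{k-1}}\quad(v=p).
\]
Here $T$ runs over the positive multiples of a period of $f$, with $|T|_p\to0$.
\end{definition}

If $v=\infty$ and $f(-m)=(-1)^{k-1}f(m)$, then $Z(k,f)=L(k,f)$. If $v=p$, then by the original definition in \cite{KL},
\begin{equation}\label{eq:KL}
L_p(k,\chi)=Z(k,f),\qquad\text{where } f(m)=\chi(m)\omega(m)^{k-1}\text{ for }p\nmid m .
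\end{equation}

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_J$ be non-zero admissible functions, $J\ge1$. Let $\alpha_1,\dots,\alpha_J$ be non-zero algebraic numbers with $\alpha_a/\alpha_{a'}\notin\Q$ for $a\ne a'$, and put
\[
\theta_k=\sum_{a=1}^J\alpha_a^{k-1}Z(k,f_a).
\]
There is $c>0$ such that, for every number field $K\subset\C_v$ and every $s\ge2$,
\[
\dim_K\bigl(K+K\theta_2+\dots+K\theta_s\bigr)\ \ge\ c\,\sqrt{\frac{s}{[K:\Q]\log s}} .
\]
\end{theorem}

Taking roots of unity for the $\alpha_a$ isolates a residue class.

\begin{corollary}\label{cor:KL}
Let $p$ be a prime, $\chi$ an even Dirichlet character, and $r\ge1$, $k_0$ integers. There is $c>0$ such that, for every number field $K\subset\C_p$ and every $s\ge2$, the numbers
\[
1,\qquad L_p(k,\chi)\quad\bigl(2\le k\le s,\ k\equiv k_0\ (\mathrm{mod}\ r)\bigr)
\]
span a $K$-vector space of dimension at least $c\sqrt{s/([K:\Q]\log s)}$. In particular:
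\begin{itemize}
\item For every $K$, the integers $k\ge2$ with $L_p(k,\chi)\notin K$ meet every arithmetic progression. They are therefore dense in $\Z_p$.
\item The field generated by the numbers above has degree at least $c^2s/\log s$ over $\Q$ (possibly infinite).
\end{itemize}
\end{corollary}

The next theorem is quantitative, so even for $v=\infty$ it does not follow from algebraic independence. By Dirichlet's theorem, its exponent cannot be lowered to $1$.

\begin{theorem}\label{thm:approx}
Let $r$ be a positive even integer and $k_0$ an integer. Let $f\neq0$ be an admissible function with rational values such that $f(-m)=(-1)^{k_0-1}f(m)$. There is $C>0$ with the following property. If $s$ is sufficiently large and $H\ge H_0(s)$, then
\[
\max_{\substack{2\le k\le s\\ k\equiv k_0\,(r)}}\Bigl|Z(k,f)-\frac{p_k}{q}\Bigr|_v\ >\ H^{-1-C\sqrt{(\log s)/s}}
\]
for all integers $q\ne0$ and $p_k$ of absolute value at most $H$.
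\end{theorem}

These results fall short of what is expected. They do not prove the irrationality of any individual $p$-adic value, nor of a positive proportion of the values.

The proof starts from the generating function $F(X)=\sum_kZ(k,f)X^{k-1}$. If $d$ is a period of $f$, the expansion of $F$ at any point of $d\Z$ differs from its expansion at $0$ by a rational function. A sum $\sum_aF_a(\alpha_aX)$ has no such lattice of good points. We regain one by passing to several variables: we choose integral linear forms $\ell_a$ and a vector $\beta$ with $\ell_a(\beta)=\alpha_a$, and we expand $\sum_aF_a(\ell_a(x))$ at lattice points in the single direction $\beta$.

In section 2 these expansions are arranged into a matrix of linear forms in $1,\theta_2,\dots,\theta_s$. Its coefficients are estimated in section 3. In section 4 we show that the matrix is very close to one of small rank, but has full rank whenever the $\theta_k$ are replaced by algebraic numbers. The theorems are deduced in section 5.

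Several ingredients come from earlier work. The binomial factor which reduces the denominators from $e^{O(ns)}$ to $e^{O(n\log s)}$ is Fischler's \cite{Fis}. Matrices of Hankel type were used for irrationality by Zudilin \cite{Zud} and Fauzan \cite{Fau}. The passage from an approximation measure to a dimension bound by Dirichlet's principle is used, for a fixed weight, by J.~Li \cite{Li}. The commutative algebra in Lemma~\ref{lem:newton} is Kouchnirenko's \cite{Kou}.

\section{Construction of the linear forms}
We keep the data of Theorem~\ref{thm:main}. Let $K_0$ be the number field generated by the $\alpha_a$ and the values of the $f_a$. Let $d$ be a common period of the $f_a$, divisible by $p^2$ if $v=p$. The letter $C$ denotes positive constants which depend only on these data and may change from line to line. The integer $n$ is always sufficiently large in terms of $s$.

\begin{lemma}\label{lem:F}
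Let $f$ be admissible of period $d$.
\begin{enumerate}
\item[(i)] $Z(k,f)$ is well defined and $|Z(k,f)|_v=O(k)$. It vanishes if $f(-m)=(-1)^kf(m)$.
\item[(ii)] Let $F(X)=\sum_{k\ge2}Z(k,f)X^{k-1}$ for $|X|_v<1$. If $v=\infty$, then $F$ is meromorphic on $\C$ with at most simple poles at the integers, and $F(X)=O(|X|)$ for $|X|\in\frac12+\Z$.
\item[(iii)] For $l\in d\Z$ we have, with $\sgn(0)=0$,
\begin{equation}\label{eq:shift}
F(X+l)-F(X)=\sum_{m\in\Z}\frac{\sgn(m+l)-\sgn(m)}2\cdot\frac{f(m)}{m-X}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
For $v=\infty$, (i) is clear, and (ii), (iii) follow from
\[
F(X)=\frac12\sum_{m\ne0}\sgn(m)f(m)\Bigl(\frac1{m-X}-\frac1m\Bigr).
\]

Let $v=p$, $T=dT'$ and $S_j(T)=\sum_{m=1}^Tf(m)m^{-j}$. Then
\[
\frac{S_j(T)}T=\frac1d\sum_{\substack{1\le m\le d\\ p\nmid m}}\frac{f(m)}{m^j}\sum_{i\ge0}\binom{-j}{i}\Bigl(\frac dm\Bigr)^i\cdot\frac1{T'}\sum_{l=0}^{T'-1}l^i .
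\]
The last average has absolute value at most $p$, and it tends to the $i$-th Bernoulli number. So $S_j(T)/T$ converges and is bounded uniformly in $j$ and $T$. If $f(-m)=(-1)^kf(m)$, the substitution $m\mapsto T-m$ gives
\[
2S_{k-1}(T)=-(k-1)TS_k(T)+O(|T|_p^2)=O(|T|_p^2).
\]
This proves (i). The uniform bound also gives
\[
F(X)=-\lim_T\frac1T\sum_{m=1}^Tf(m)\log_p\Bigl(1-\frac Xm\Bigr).
\]
In $F(X+d)-F(X)$ the sum telescopes, and we get
\[
F(X+d)-F(X)=\lim_T\frac1T\sum_{-d<m<0}f(m)\log_p\Bigl(1+\frac T{m-X}\Bigr)=\sum_{-d<m<0}\frac{f(m)}{m-X}.
\]
Since $f(0)=0$, this is \eqref{eq:shift} for $l=d$. The general case follows by iteration.
\end{proof}

Write $F_a$ for the function attached to $f_a$. Let $d\beta_1,\dots,d\beta_g$ be a $\Z$-basis of $\Z\alpha_1+\dots+\Z\alpha_J$. The coordinates of $\beta=(\beta_1,\dots,\beta_g)$ are linearly independent over $\Q$. There are linear forms $\ell_a$ in $x=(x_1,\dots,x_g)$, with coefficients in $d\Z$, such that $\ell_a(\beta)=\alpha_a$.

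For $U\in\Z^g$ define a rational function of $z$ by
\[
H_U(z)=\sum_{a=1}^J\sum_{m\in\Z}\frac{\sgn(m+\ell_a(U))-\sgn(m)}2\cdot\frac{f_a(m)}{m-\alpha_az}.
\]
By \eqref{eq:shift},
\begin{equation}\label{eq:key}
\sum_{a=1}^JF_a\bigl(\ell_a(U+z\beta)\bigr)=\sum_{k\ge2}\theta_kz^{k-1}+H_U(z).
\end{equation}

Fix a vector $e$ of the standard basis of $\Z^g$ with $\ell_1(e)\ne0$, and put
\[
d_0=\sum_{a=1}^J\bigl(|\ell_a(e)|+1\bigr),\qquad \kappa=g+4d_0+3,\qquad \mu=\Bigl\lfloor\frac{s}{\kappa+1}\Bigr\rfloor .
\]
Until section 5 we assume $s\ge\kappa+1$, so that $\mu\geq1$. All boxes in the index sets below consist of integer points. Let
\[
\Omega=[-(\kappa+1)n,(\kappa+1)n]^g,\qquad M=4\max_{a,\ U\in\Omega}|\ell_a(U)|\le Cn,
\]
\[
b(X)=\binom{X+M}{2M+1}=\frac{1}{(2M+1)!}\prod_{|m|\le M}(X-m),\qquad P(x)=\prod_{a=1}^Jb\bigl(\ell_a(x)\bigr).
\]
For $\xi=(\xi_2,\dots,\xi_s)$ and $U\in\Omega$, we define
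\begin{equation}\label{eq:E}
E_\xi(U,z)=P(U+z\beta)\Bigl(\sum_{k=2}^s\xi_kz^{k-1}+H_U(z)\Bigr).
\end{equation}
Each denominator $m-\alpha_az$ occurring in $H_U$ equals $m'-\ell_a(U+z\beta)$ for an integer $m'$ between $0$ and $\ell_a(U)$. It is cancelled by a factor of $P$, so $E_\xi(U,z)$ is a polynomial in $z$.

\begin{definition}
The matrix $\A(\xi)$ has rows and columns indexed by
\[
(u,i)\in[0,n)^g\times[0,\mu),\qquad (u',j,\gamma)\in[-\kappa n,\kappa n]^g\times[0,\kappa\mu]\times[0,2n]^g .
\]
With $\binom x\gamma=\prod_\nu\binom{x_\nu}{\gamma_\nu}$, its entries are
\begin{equation}\label{eq:entry}
\frac{d^i}{dz^i}\biggl(\binom{u+z\beta}{\gamma}\,\frac{d^j}{dz^j}E_\xi(u+u',z)\biggr)\bigg|_{z=0}.
\end{equation}
We denote the number of rows by $N=\mu n^g$.
\end{definition}

Each entry is a linear form in $1,\xi_2,\dots,\xi_s$ with coefficients in $K_0$. Note that $i+j<s$ in \eqref{eq:entry}.

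\section{Estimation for the coefficients}
Let $L=\max(2M+1,2n)\le Cn$. Let $D_n$ be the least common multiple of all products of at most $s$ distinct integers in $[1,L]$.

\begin{lemma}\label{lem:binom}
We have $\log D_n\le Cn\log s$. For $m\in\Z$, $0\le l\le L$ and $j\le s$, the coefficient of $z^j$ in $\binom{m+z}{l}$ belongs to $D_n^{-1}\Z$ and has absolute value at most $2^{|m|+l}$.
\end{lemma}
\begin{proof}
A prime $q>\sqrt L$ divides $D_n$ at most $\min(s,\lfloor L/q\rfloor)$ times. Each smaller prime contributes at most $s\log L$ to $\log D_n$. Chebyshev's bound $\sum_{q\le y}\log q\le2y$ gives
\[
\log D_n\le\sum_{i=1}^s\frac{2L}{i}+s\sqrt L\log L\le Cn\log s .
\]
The assertion on denominators follows from
\[
\binom{m+z}{l}=\sum_{i=0}^l\binom m{l-i}\binom zi,\qquad
\binom zi=\pm\frac zi\prod_{0<i'<i}\Bigl(1-\frac z{i'}\Bigr)\quad(i\ge1).
\]
On $|z|=1$ we have $|\binom{m+z}l|\le\binom{|m|+l}l$, and Cauchy's inequality gives the last bound.
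\end{proof}

\begin{proposition}\label{prop:coef}
There is a positive integer $D\le e^{Cn\log s}$ with the following property. After multiplication by $D$, all coefficients of the linear forms \eqref{eq:entry} are algebraic integers whose conjugates have absolute value at most $e^{Cn\log s}$. The same holds for the derivatives of order $<s$ at $z=0$ of $\binom{u+z\beta}{\gamma}$ and of $b(\ell_a(U+z\beta))$, $U\in\Omega$.
\end{proposition}
\begin{proof}
For $0\le m<l$ we have
\[
\frac1{X-m}\binom Xl=\binom Xm\binom{X-m-1}{l-m-1}\int_0^1y^m(1-y)^{l-m-1}\,dy .
\]
The integral is at most $1$. Its denominator divides the least common multiple of $1,\dots,l$, hence divides $D_n$ if $l\le L$. We apply this identity to the terms of $P(U+z\beta)H_U(z)$ and then use the Leibniz rule.

Each number in question becomes a sum of $O_s(n)$ terms. Each term is a product of at most $g+J+1$ coefficients as in Lemma~\ref{lem:binom} with $|m|\le Cn$, at most one such integral, and an element of a finite subset of $K_0$ independent of $n$. So we can take $D=c_sD_n^{g+J+2}$, where the integer $c_s$ does not depend on $n$.
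\end{proof}

\section{Estimation of the rank}
\subsection{Approximation by a matrix of small rank}
Let $\theta=(\theta_2,\dots,\theta_s)$.

\begin{proposition}\label{prop:small}
For every integer $y\ge1$ we can write $\A(\theta)=\A'+\A''$, where
\[
\rank\A'\le C(y+n)n^{g-1},
\]
and the entries of $\A''$ have absolute value at most $2^{-y}e^{Cn\log s}$ in $\C_v$.
\end{proposition}
\begin{proof}
Let $P_a(x)=\prod_{a'\ne a}b(\ell_{a'}(x))$ and
\[
E(x)=\sum_{a=1}^JP_a(x)\cdot(bF_a)\bigl(\ell_a(x)\bigr).
\]
By \eqref{eq:key} we have $E_\theta(U,z)\equiv E(U+z\beta)$ modulo $z^s$, so we may use $E$ to compute $\A(\theta)$. Write $bF_a=G_a+G_a^*$, where $G_a$ is the part of degree $<y$ of the Taylor series at $0$. This splits $E$ as $E'+E''$, and $\A(\theta)$ as $\A'+\A''$.

Let $\partial=\sum_\nu\beta_\nu\,\partial/\partial x_\nu$. The column $(u',j,\gamma)$ of $\A'$ is the image of the polynomial $\binom x\gamma(\partial^jE')(x+u')$ under a fixed linear map. This polynomial lies in the span of the products $\ell_a(x)^iG(x)$ with $1\le a\le J$, $i<y$ and $\deg G\le Cn$. For each $a$, take $\ell_a$ as one of the coordinates. We see that the span has dimension at most $C(y+n)n^{g-1}$.

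To bound $\A''$, it is enough by the Leibniz rule and Proposition~\ref{prop:coef} to show that the derivatives of order $<s$ of $G_a^*$ at the points $\ell_a(U)$, $U\in\Omega$, are at most $2^{-y}e^{Cn}$.

If $v=\infty$, then $bF_a$ is holomorphic for $|X|\le M+\frac12$, and by Lemma~\ref{lem:F} it is bounded there by $e^{Cn}$. Hence $|G_a^*(X)|\le2^{-y}e^{Cn}$ for $|X|\le M/2$. Since $|\ell_a(U)|\le M/4$, Cauchy's inequality gives the claim.

If $v=p$, the coefficient of $X^j$ in $bF_a$ is at most $C(j+1)p^{2M+1}$, again by Lemma~\ref{lem:F}. Since $|\ell_a(U)|_p\le p^{-2}$, the claim follows in this case too.
\end{proof}

\subsection{A lemma concerning Newton polytopes}
Consider the ring $R=\Qb[t_1^{\pm1},\dots,t_g^{\pm1},w]$ and its commuting derivations
\[
\nabla_\nu=t_\nu\frac{\partial}{\partial t_\nu}+\beta_\nu\frac{\partial}{\partial w}\qquad(1\le\nu\le g).
\]
The \emph{exponent} of the monomial $t^uw^i$ is $(u,i)\in\Z^{g+1}$.

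We use three standard facts; see \cite[Chapter 6]{BH}. Let $\Delta$ be a lattice polytope of dimension $g+1$, and let $S$ be the graded algebra whose part of degree $k$ has as basis the lattice points of $k\Delta$.
\begin{itemize}
\item $S$ is Cohen--Macaulay of dimension $g+2$ (Hochster).
\item The Hilbert series of $S$ is a polynomial of degree at most $g+1$ divided by $(1-X)^{g+2}$ (Ehrhart).
\item Under a $\Qb$-algebra homomorphism $S\to\Qb$, the monomials of positive degree with non-zero image are exactly those in the cone over some face of $\Delta$, possibly empty.
\end{itemize}

\begin{lemma}\label{lem:newton}
Let $n>\mu$, and let $Q\in R$ be non-zero with exponents in $[0,n)^g\times[0,\mu)$. There are finite-dimensional subspaces $R_0\subset R_1\subset\cdots$ of $R$ and an ideal $I$ such that:
\begin{enumerate}
\item[(i)] $R_1$ contains $1$, $w$ and all $t_\nu^{\pm1}$. We have $R_kR_l\subset R_{k+l}$ and $\nabla_\nu R_k\subset R_k$. The elements of $R_k$ have exponents in $[-kn,kn]^g\times[0,k\mu]$.
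\item[(ii)] $R=I^l+R_{g+l}$ for every $l\ge1$.
\item[(iii)] $I\cap R_k$ lies in the span of the elements $t^{u'}w^j\nabla^\gamma Q$ with $u'\in[-kn,kn]^g$, $0\le j\le k\mu$ and $\gamma\in[0,2n]^g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a monomial $t^{u_0}w^{i_0}$ of $Q$, and put
\[
\tilde Q=t^{-u_0}(1+w)\Bigl(1+\sum_\nu(t_\nu+t_\nu^{-1})\Bigr)Q .
\]
Let $\Delta$ be the convex hull of the exponents $(u,i)$ of $\tilde Q$ and their projections $(u,0)$. It lies in $[-n,n]^g\times[0,\mu]$, and it is stable under lowering the last coordinate towards $0$. The Newton polytope of a product is the sum of those of the factors, so $\Delta$ contains the exponents of $1$, $w$ and $t_\nu^{\pm1}$. Let $R_k$ be the span of the monomials with exponent in $k\Delta$. Then (i) holds, and $R=\bigcup_kR_k$.

Let $V\subset R_1$ be the span of the $\nabla^\gamma\tilde Q$ with $\gamma\in[0,2n]^g$. For a face $\Gamma$ of $\Delta$ and $A\in R_1$, let $A_\Gamma$ be the sum of the terms of $A$ with exponent in $\Gamma$.

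\emph{Claim: if $\Gamma$ is non-empty and $0\notin\Gamma$, then $A_\Gamma$ is a non-zero monomial for some $A\in V$.}

The face $\Gamma$ is the set where an integral linear form $\eta\cdot u+\eta_0i$ attains its maximum $m$ on $\Delta$, and $m>0$.

Suppose first that $\eta_0>0$. Then $\tilde Q_\Gamma\ne0$, and $\nabla_\nu$ acts on the $\Gamma$-parts as $t_\nu\partial/\partial t_\nu$. On $\Gamma$ the vector $u$ determines $i$, and each $u_\nu$ takes at most $n+2$ values. So a polynomial of degree at most $n+1$ in each $\nabla_\nu$ kills all terms of $\tilde Q_\Gamma$ but one.

Suppose next that $\eta_0\le0$. Then $\eta\ne0$, and $m$ is the maximum of $\eta\cdot u$ on $\Delta$. Let $Q^*\neq0$ be the sum of the terms of $\tilde Q$ with $\eta\cdot u=m$. On such terms the operator $\sum_\nu\eta_\nu\nabla_\nu-m$ acts as $(\eta\cdot\beta)\,\partial/\partial w$. Here $\eta\cdot\beta\ne0$, because the $\beta_\nu$ are linearly independent over $\Q$. Applying the operator $\deg_wQ^*\le\mu$ times, we turn $Q^*$ into a non-zero element which does not involve $w$. Its exponents lie in $\Gamma$, and we isolate one term as before. Since $\mu+n+1\le2n$, the claim is proved.

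Now let $S=\bigoplus_kR_k\tau^k$. By the claim and the third fact above, a homomorphism $S\to\Qb$ which kills $\tau$ and $\tau V$ kills every element of positive degree. So for generic $Q_1,\dots,Q_{g+1}\in V$, the elements
\[
\tau Q_1,\ \dots,\ \tau Q_{g+1},\ \tau
\]
form a homogeneous system of parameters. As $S$ is Cohen--Macaulay, they form a regular sequence. We take $I=(Q_1,\dots,Q_{g+1})\subset R$.

By the second fact, the quotient of $S$ by this sequence vanishes in degrees $k\ge g+2$. For these $k$ we get $R_k=R_{k-1}+\sum_iQ_iR_{k-1}$, whence $R=I+R_{g+1}$. Multiplying by products of $l$ of the $Q_i$ gives $I^l\subset I^{l+1}+R_{g+l+1}$, and (ii) follows by induction.

Let $A\in I\cap R_k$. For large $l$, the element $\tau^l\cdot A\tau^k$ lies in the ideal $(\tau Q_1,\dots,\tau Q_{g+1})$ of $S$. Since $\tau$ is not a zero divisor modulo this ideal, $A\tau^k$ lies in it as well. Hence $A\in\sum_iQ_iR_{k-1}$, and the Leibniz rule applied to $\tilde Q$ gives (iii).
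\end{proof}

\subsection{The rank at algebraic points}
By a \emph{system} we mean a map $Y\colon\Z^g\to\Qb[[z]]$, written $U\mapsto Y(U,z)$. Systems correspond bijectively to linear forms $\Lambda_Y$ on $R$, by
\[
\Lambda_Y(t^Uw^j)=\frac{d^j}{dz^j}Y(U,z)\Big|_{z=0}.
\]
A polynomial $G(x)$ acts on systems as multiplication by $G(U+z\beta)$, and we define $(\mathsf SY)(U,z)=Y(U+e,z)$. Checking on $G=x_\nu$ and on monomials $A$, we find
\begin{equation}\label{eq:dual}
\Lambda_{GY}(A)=\Lambda_Y\bigl(G(\nabla)A\bigr),\qquad \Lambda_{\mathsf SY}(A)=\Lambda_Y(t^eA)\qquad(A\in R).
\end{equation}
For $\xi\in\Qb^{\,s-1}$ we regard $E_\xi$ as a system, by setting it equal to $0$ outside $\Omega$.

We first find a difference equation for $E_\xi$. Define
\[
\varphi(x)=\sum_{a=1}^J\sum_{m\in\Z}\frac{\sgn(m+\ell_a(e))-\sgn(m)}2\cdot\frac{f_a(m)}{m-\ell_a(x)}.
\]
By periodicity,
\begin{equation}\label{eq:cocycle}
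H_{U+e}(z)-H_U(z)=\varphi(U+z\beta)\qquad(U\in\Z^g).
\end{equation}

\begin{lemma}\label{lem:poles}
For integers $T>T'$, the function $H_{Te}-H_{T'e}$ has at least $T-T'$ poles. In particular, $\varphi(Te+z\beta)$ is not the zero function for any $T$.
\end{lemma}
\begin{proof}
The closed interval with end points $-T\ell_1(e)$ and $-T'\ell_1(e)$ consists of at least $T-T'$ periods, and its end points are in $d\Z$. So it contains at least $T-T'$ integers $m\ne0$ with $f_1(m)\ne0$. Each of them gives a pole of the part $a=1$ at $z=m/\alpha_1$. The parts $a\neq1$ have no pole there, because $\alpha_a/\alpha_1\notin\Q$.
\end{proof}

We can write $P(x+e)/P(x)=A_1(x)/B_1(x)$ and $\varphi=\varphi_1/\varphi_2$, with polynomials of degree at most $d_0$. Here $A_1$, $B_1$ and $\varphi_2$ are products of factors $\ell_a(x)-m$, so they do not vanish identically on any line $U+z\beta$. Put
\[
A_2(x)=A_1(x+e)\varphi_1(x+e)\varphi_2(x),\qquad B_2(x)=B_1(x)\varphi_1(x)\varphi_2(x+e),
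\]
\[
\Pi=A_1P\varphi,\qquad \Lop_1=B_1\mathsf S-A_1,\qquad \Lop_2=B_2\mathsf S-A_2,\qquad \Lop=\Lop_2\Lop_1 .
\]
A direct computation gives
\begin{equation}\label{eq:Pi}
B_2(x)\Pi(x+e)=A_2(x)\Pi(x).
\end{equation}
If $U,U+2e\in\Omega$, then \eqref{eq:E}, \eqref{eq:cocycle} and \eqref{eq:Pi} give
\begin{equation}\label{eq:diff}
(\Lop_1E_\xi)(U,z)=\Pi(U+z\beta),\qquad(\Lop E_\xi)(U,z)=0 .
\end{equation}
We have $\Lop=C_0+C_1\mathsf S+C_2\mathsf S^2$ with polynomials $C_i(x)$ of degree at most $4d_0$. It is essential that this bound does not depend on $n$ or $s$.

\begin{proposition}\label{prop:full}
If $n>\mu$, then $\rank\A(\xi)=N$ for every $\xi\in\Qb^{\,s-1}$.
\end{proposition}
\begin{proof}
Put $\Lambda=\Lambda_{E_\xi}$. By \eqref{eq:dual}, the entry \eqref{eq:entry} equals
\[
\Lambda\Bigl(t^{u'}w^j\cdot\tbinom{\nabla}{\gamma}(t^uw^i)\Bigr).
\]
Assume that the rows are linearly dependent. Then there is a non-zero $Q$, with exponents in $[0,n)^g\times[0,\mu)$, such that $\Lambda(t^{u'}w^j\nabla^\gamma Q)=0$ for all column indices $(u',j,\gamma)$. Take $R_k$ and $I$ as in Lemma~\ref{lem:newton}.

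\emph{Step 1: extension to all of $\Z^g$.} By (iii), $\Lambda$ vanishes on $I\cap R_\kappa$. By (ii), $R=I+R_\kappa$. So there is a system $Y$ such that $\Lambda_Y$ vanishes on $I$ and agrees with $\Lambda$ on $R_\kappa$.

\emph{Step 2: $\Lop Y=0$ on all of $\Z^g$.} By \eqref{eq:dual} we have $\Lambda_{\Lop Y}=\Lambda_Y\circ\Lop^*$, where
\[
\Lop^*A=\sum_{i=0}^2t^{ie}C_i(\nabla)A .
\]
The $\nabla_\nu$ are derivations, so $\Lop^*$ maps $I^{4d_0+1}$ into $I$. Thus $\Lambda_{\Lop Y}$ vanishes on $I^{4d_0+1}$. If $A\in R_{\kappa-2}$, then $\Lop^*A\in R_\kappa$, and \eqref{eq:diff} gives
\[
\Lambda_{\Lop Y}(A)=\Lambda(\Lop^*A)=\Lambda_{\Lop E_\xi}(A)=0 .
\]
By (ii) we have $R=I^{4d_0+1}+R_{\kappa-2}$. Hence $\Lop Y=0$.

\emph{Step 3: $(\Lop_1Y)(0,z)\ne0$.} The monomials $w^j$ and $t^ew^j$ lie in $R_\kappa$ for $j<\kappa$. Therefore
\[
(\Lop_1Y)(0,z)\equiv(\Lop_1E_\xi)(0,z)=\Pi(z\beta)\pmod{z^\kappa}.
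\]
By Lemma~\ref{lem:poles}, $\Pi(z\beta)\ne0$. Each of $A_1(z\beta)$, $P(z\beta)$ and $\varphi(z\beta)$ vanishes to order at most $d_0$ at $z=0$. Since $3d_0<\kappa$, the assertion follows.

\emph{Step 4: counting poles.} The algebra $R/I$ has finite dimension, so $I$ contains a non-zero polynomial in $w$. Hence all the series $Y(U,z)$ satisfy one linear differential equation with constant coefficients, and we can write
\[
Y(U,z)=\sum_\lambda Y_\lambda(U,z)\exp(\lambda z),\qquad Y_\lambda(U,z)\in\Qb[z],
\]
with finitely many $\lambda$. The exponentials are linearly independent over $\Qb[z]$. So $\Lop Y_\lambda=0$ for every $\lambda$, and we can fix $\lambda$ with $(\Lop_1Y_\lambda)(0,z)\ne0$.

Consider the two sequences $(\Lop_1Y_\lambda)(Te,z)$ and $\Pi(Te+z\beta)$, $T\ge0$. By Step 2 and \eqref{eq:Pi}, they satisfy the same recurrence of order one. Its leading coefficient $B_2(Te+z\beta)$ is non-zero by Lemma~\ref{lem:poles}. Hence there is a non-zero $\rho\in\Qb(z)$ with
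\[
(\Lop_1Y_\lambda)(Te,z)=\rho(z)\,\Pi(Te+z\beta)\qquad(T\ge0).
\]
Put $y_T=Y_\lambda(Te,z)/P(Te+z\beta)$. After division by $(A_1P)(Te+z\beta)$, the last equation reads $y_{T+1}-y_T=\rho(z)\varphi(Te+z\beta)$. Summing and using \eqref{eq:cocycle}, we obtain
\[
y_T-y_0=\rho(z)H_{Te}(z).
\]
The left side has at most $2\deg P$ finite poles. By Lemma~\ref{lem:poles}, the number of poles of the right side tends to infinity with $T$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:approx}}
Let $K\supset K_0$ be a number field. For a place $\pl$ of $K$, let $|\cdot|_\pl$ be the absolute value which extends the usual one of the place of $\Q$ below $\pl$. Let $\sigma_\pl$ be the local degree divided by $[K:\Q]$. The height of $\xi\in K^{s-1}$ is
\[
h(\xi)=\sum_\pl\sigma_\pl\log\max\bigl(1,|\xi_2|_\pl,\dots,|\xi_s|_\pl\bigr).
\]
If $\pl$ lies above $v$, the formulas defining $\theta_k$ converge in the completion $K_\pl$. We call the result $\theta_{k,\pl}$.

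\begin{proposition}\label{prop:ineq}
There is $C_*>0$, independent of $K$ and of $s\ge2$, with the following property. Let $\Sigma$ be a non-empty set of places of $K$ above $v$, and put $\sigma=\sum_{\pl\in\Sigma}\sigma_\pl$. Let $\xi\in K^{s-1}$ and $X\ge X_0(s,\sigma)$ satisfy
\[
|\xi_k-\theta_{k,\pl}|_\pl\le e^{-X}\qquad(2\le k\le s,\ \pl\in\Sigma).
\]
Then
\[
h(\xi)\ge\sigma X\biggl(1-C_*\sqrt{\frac{\log s}{\sigma s}}\,\biggr).
\]
\end{proposition}
\begin{proof}
For $s\le\kappa$ the inequality is trivial once $C_*$ is large. Otherwise put
\[
\varepsilon=\sqrt{\frac{\log s}{\sigma s}},\qquad n=\Bigl\lceil\frac{X}{\varepsilon s}\Bigr\rceil,\qquad y=\Bigl\lceil\frac X{\log2}\Bigr\rceil .
\]
We choose $X_0$ so that $n$ is large enough for the preceding sections. Let $N'=C(y+n)n^{g-1}$ be the bound for the rank in Proposition~\ref{prop:small}. Then
\begin{equation}\label{eq:param}
\frac{N'}N\le\frac{C(X+n)}{sn}\le C\varepsilon,\qquad n\log s\le2\varepsilon\sigma X .
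\end{equation}

By Proposition~\ref{prop:full}, the matrix $D\A(\xi)$ has a non-zero minor $\mathcal D\in K$ of size $N$. By Proposition~\ref{prop:coef},
\[
\log|\mathcal D|_\pl\le N\log\max\bigl(1,|\xi_2|_\pl,\dots,|\xi_s|_\pl\bigr)
\]
at each finite place. At each infinite place the same holds with an additional term $CNn\log s$.

Let $\pl\in\Sigma$. We apply Proposition~\ref{prop:small} to an embedding $K\to\C_v$ which defines $\pl$. The constants can be chosen uniformly, since $K_0$ has finitely many embeddings. We find that $D\A(\xi)$ is the sum of two matrices. The first has rank at most $N'$ and entries at most $e^{Cn\log s}$. The second has entries at most $e^{Cn\log s-X}$.

Expand $\mathcal D$ by multilinearity in the columns. The terms with more than $N'$ columns from the first matrix vanish. Since $\log(2^NN!)\le Nn$ for large $n$, we get
\[
\log|\mathcal D|_\pl\le CNn\log s-(N-N')X .
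\]
The product formula now gives
\[
0\le h(\xi)+Cn\log s-\sigma X(1-N'/N),
\]
and the assertion follows from \eqref{eq:param}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $K$ by $KK_0$ does not increase the dimension, and it multiplies the degree by at most $[K_0:\Q]$. So we may assume $K\supset K_0$. Let $\pl$ be the place defined by $K\subset\C_v$, and put $\sigma=\sigma_\pl\ge1/[K:\Q]$. Let $m\ge1$ be the dimension in question, and let $\psi_1,\dots,\psi_m\in K_\pl$ be a basis of the space. In this proof the implied constants may depend on everything except a large real parameter $H$.

Put $H_v=H$ if $v=\infty$, and $H_v=1$ if $v=p$. There are $\gg H^{(m+1)[K:\Q]}$ tuples $(q,p_1,\dots,p_m)$ of integers of $K$ whose conjugates have absolute value at most $H/2$. The vectors $(q\psi_i-p_i)_i$ lie in a ball of radius $O(H_v)$ in $K_\pl^m$, a space of dimension $m\sigma[K:\Q]$ over $\Q_v$. By the pigeonhole principle there is a non-zero tuple, with conjugates at most $H$, such that
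\[
|q\psi_i-p_i|_\pl\ll H_vH^{-(1+1/m)/\sigma}\qquad(1\le i\le m).
\]

By the product formula, a non-zero integer of $K$ with conjugates at most $H$ has absolute value at least $H_vH^{-1/\sigma}$ at $\pl$. For large $H$ it follows that $q\ne0$ and $|p_i|_\pl\ll|q|_\pl$. Moreover $|q|_\pl=H_vH^{-\eta/\sigma}$ for some $\eta\in[0,1]$.

Write each $\theta_k$ as a $K$-linear combination of the $\psi_i$, and define $\xi_k$ by substituting $p_i/q$ for $\psi_i$. Then $|\xi_k-\theta_k|_\pl\le e^{-X}$, where
\[
\sigma X=\Bigl(1+\frac1m-\eta\Bigr)\log H-O(1),\qquad h(\xi)\le(1-\eta)\log H+O(1).
\]
Hence $h(\xi)\le\frac m{m+1}\sigma X+O(1)$, and $X\to\infty$ as $H\to\infty$. Proposition~\ref{prop:ineq} with $\Sigma=\{\pl\}$ gives
\[
\frac1{2m}\le\frac1{m+1}\le C_*\sqrt{\frac{[K:\Q]\log s}{s}} ,
\]
which proves the theorem.
\end{proof}

To isolate a residue class, let $r$ be even, and let $f\ne0$ be admissible with $f(-m)=(-1)^{k_0-1}f(m)$. Take a primitive $r$-th root of unity $\zeta_r$, and put
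\begin{equation}\label{eq:filter}
J=\frac r2,\qquad \alpha_a=\zeta_r^{a},\qquad f_a=\frac2r\,\zeta_r^{a(1-k_0)}f\qquad(1\le a\le J).
\end{equation}
The ratio of two distinct $\alpha_a$ is not real, so these data satisfy the hypothesis of Theorem~\ref{thm:main}. By Lemma~\ref{lem:F}, $Z(k,f)=0$ if $k-k_0$ is odd. If $k-k_0$ is even, then $\zeta_r^{k-k_0}$ is a $J$-th root of unity. Therefore
\begin{equation}\label{eq:theta}
\theta_k=\frac1J\sum_{a=1}^J\zeta_r^{a(k-k_0)}Z(k,f)=
\begin{cases}Z(k,f)&(k\equiv k_0\bmod r),\\ 0&(\text{otherwise}).\end{cases}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:KL}]
Passing to a subprogression, we may assume that $2(p-1)$ divides $r$. Put $f(m)=\chi(m)\omega(m)^{k_0-1}$ for $p\nmid m$, and $f(m)=0$ otherwise. Then $f(1)=1$, and $f(-m)=(-1)^{k_0-1}f(m)$ because $\chi$ is even. By \eqref{eq:KL} we have $L_p(k,\chi)=Z(k,f)$ for all $k\equiv k_0\pmod r$. The bound now follows from \eqref{eq:theta} and Theorem~\ref{thm:main}.

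For the first consequence, fix $K$ and let $s\to\infty$. For the second, suppose that the values are algebraic, and take for $K$ the field they generate. The dimension is then $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We use the data \eqref{eq:filter} and $K=K_0=\Q(\zeta_r)$. Since $f$ has rational values, $Z(k,f)$ lies in $\Q_v$. By \eqref{eq:theta}, we then have $\theta_{k,\pl}=\theta_k$ for every place $\pl$ above $v$. We take for $\Sigma$ the set of all these places, so that $\sigma=1$.

Put $\xi_k=p_k/q$ for $k\equiv k_0\pmod r$, and $\xi_k=0$ otherwise. Then $h(\xi)\le\log H$. Let $\varepsilon=C_*\sqrt{(\log s)/s}$, and let $s$ be so large that $\varepsilon<1/2$. Suppose that the maximum in the theorem is at most $H^{-1-2\varepsilon}$. For $H\ge H_0(s)$ we can apply Proposition~\ref{prop:ineq} with $X=(1+2\varepsilon)\log H$, and we obtain
\[
1\ge(1+2\varepsilon)(1-\varepsilon)>1 .
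\]
This contradiction proves the theorem with $C=2C_*$.
\end{proof}

\end{document}
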